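# Prescribing a Positive Proportion of the Spectrum under Positive Ricci Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we show that a fixed proportion of the Laplace spectrum can be chosen freely among metrics of positive Ricci curvature. Given $n\ge 20$ and any $N$ numbers in an interval $[1,Q]$, we construct such a metric on $S^3\times S^3\times S^{n-6}$. It has all the given numbers as eigenvalues, repetitions included, and at most $C(n,Q)N$ eigenvalues in $[0,Q]$. Moreover, the largest possible multiplicity of the $k$th eigenvalue under nonnegative Ricci curvature has exact order $k$ in these dimensions. Thus the bound $O(k^{1-1/n})$, valid for each fixed metric, does not hold uniformly, and neither does any bound $o(k)$. The metrics are invariant under a five-dimensional torus whose orbits are sheared along Hilbert's space-filling curve. Each prescribed eigenvalue belongs to its own character of the torus and is adjusted by its own parameter.

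## 1. Introduction

How strongly curvature restricts the spectrum of a closed Riemannian manifold is a basic question of spectral geometry. On a surface, the multiplicity $m_k$ of the $k$th eigenvalue is bounded in terms of $k$ and the topology [5]. In dimension $n\ge3$ any finite part of the spectrum can be prescribed [8], even with negative Ricci curvature [17]. Nonnegative Ricci curvature destroys this freedom: the inequalities of Cheng [4] and Gromov [11] then bound $m_k$ in terms of $k$ and $n$ alone [12, 15]. This paper shows that nevertheless a positive proportion of the eigenvalues remains free, and determines the order of the largest multiplicity in all dimensions $n\ge20$.

For a fixed metric, Hörmander's remainder estimate [14] gives $m_k=O(k^{1-1/n})$, and the round sphere attains this order. The constant depends on the metric. Hassannezhad, Kokarev and Polterovich [12, Open Problem 2] asked whether the linear growth in their uniform bound
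$$m_k\le C(n)\big(k+\operatorname{Vol}(M)(\kappa^{n/2}+\operatorname{inj}^{-n})\big),\qquad \operatorname{Ric}\ge-(n-1)\kappa, \tag{1.1}$$
is optimal, or whether $k$ can be replaced by $k^{1-1/n}$. With the additive term present, Heisenberg manifolds answer the question quickly (Remark 2.3). The harder case is $\operatorname{Ric}\ge0$, where $m_k\le C(n)k$ holds with no additive term. In this class we have found no example in the literature that exceeds the order of the sphere.

In this paper we construct metrics with $\operatorname{Ric}>0$ on one fixed simply connected manifold in which $N$ out of the first $O(N)$ eigenvalues take arbitrary prescribed values. To see the mechanism, consider a manifold on which a torus acts isometrically. Functions that transform by different characters do not interact, and each character sees a potential given by its squared length in the metric dual to the orbit. We let the shape of the orbit vary so that $N$ different characters become short at $N$ different places. Their lowest eigenvalues can then be moved separately, which requires $N$ scalar equations and no control of tunnelling. The difficulty is to visit so many characters without creating negative Ricci curvature or too many other eigenvalues. A space-filling curve is suited to this, since it visits many lattice points while staying close to its own averages.

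Warped products in which a slowly growing sphere compensates for shrinking directions go back to Nabonnand [19], Bérard-Bergery [1] and Wei [22], and we use Wei's profile for the sphere. Pan and Wei [20] obtained Ricci limit spaces with large singular sets in this way. Dai, Honda, Pan and Wei [9] showed that the singular set can dominate the eigenvalue count. This is the closest earlier work, and our counting argument uses the same effect. Slow deformation of a cross section through positively curved metrics is also a known device; see for instance [7, 21].

That a shear places different Fourier modes at different positions is familiar from the Landau Hamiltonian and from Heisenberg manifolds [10]. Multiplicities of generic torus-invariant metrics are studied in [6]. For Dirichlet multiplicities of Euclidean domains, the subject of another question in [12], we refer to [3].

The rest of the paper has three parts. Section 2 fixes the setting, proves the linear upper bound and collects the tools we need. Section 3 contains the main results, the construction and the proofs. Section 4 summarizes and lists what remains open.

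## 2. Eigenvalue multiplicities under nonnegative Ricci curvature

Let $(M,g)$ be a closed connected $n$-manifold with Laplace eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. We write $m_k(g)$ for the multiplicity of $\lambda_k$ and $\mathcal N_g(\lambda)$ for the number of eigenvalues in $[0,\lambda]$. The next two statements are standard.

**Lemma 2.1 (Counting by covering).** *If $\operatorname{Ric}\ge0$ and $M$ is covered by $J$ balls of radius $d$, then $\mathcal N_g(\lambda)\le C(n)(1+d\sqrt\lambda)^nJ$ for all $\lambda>0$.*

*Proof.* The Li–Yau bound $p_t(x,x)\le C(n)/\operatorname{Vol}B(x,\sqrt t)$ for the heat kernel [16] gives
$$\mathcal N_g(\lambda)\le e\int_Mp_{1/\lambda}(x,x)\,dx\le C(n)\int_M\frac{dx}{\operatorname{Vol}B(x,\lambda^{-1/2})}.$$
If $x$ lies in a ball $B$ of the cover, then $B\subset B(x,2d)$. By Bishop–Gromov, $\operatorname{Vol}B\le(1+2d\sqrt\lambda)^n\operatorname{Vol}B(x,\lambda^{-1/2})$. Summing over the cover proves the claim. ∎

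**Proposition 2.2 (Linear upper bound).** *If $\operatorname{Ric}\ge0$, then $m_k(g)\le C(n)k$ for all $k\ge1$.*

*Proof.* Put $d^2=2^{n+5}/\lambda_k$ and take a maximal $d$-separated set $x_1,\dots,x_J$. The functions $(1-2\operatorname{dist}(x_j,\cdot)/d)_+$ are positive on disjoint sets. By Bishop–Gromov their Rayleigh quotients are at most $2^{n+4}/d^2<\lambda_k$. Hence $J\le k$, and Lemma 2.1 bounds $\mathcal N_g(\lambda_k)$ by $C(n)k$. ∎

**Remark 2.3.** In (1.1) the term $k$ cannot be replaced by any function $F(k)=o(k)$. Consider the circle bundle over a square flat torus of area $2\pi d$, with fibre length $2\pi$ and curvature equal to the area form. Its curvature and injectivity radius are controlled uniformly in $d\in\mathbb N$, so the additive term in (1.1) is $O(d)$. The $q$th Fourier mode has the eigenvalue $q^2+q$ with multiplicity $qd$ [10], and the index of this eigenvalue is at most $C(q)d$. Now fix $q$ large and let $d\to\infty$. Products with a fixed torus cover all $n\ge3$. These manifolds do not have nonnegative Ricci curvature.

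### 2.1. Curvature formulas and a zero theorem

We recall two curvature formulas; see [2, Chapters 1 and 9]. First let $g=dr^2+g_r$ and $S=\frac12g_r^{-1}\partial_rg_r$, and let primes denote $\partial_r$. For $X,Y$ tangent to a slice,
$$\begin{aligned}\operatorname{Ric}(\partial_r,\partial_r)&=-\operatorname{tr}S'-\operatorname{tr}S^2,\\ \operatorname{Ric}(\partial_r,X)&=(\operatorname{div}S)(X)-X(\operatorname{tr}S),\\ \operatorname{Ric}(X,Y)&=\operatorname{Ric}_{g_r}(X,Y)-g_r\big((S'+(\operatorname{tr}S)S)X,Y\big).\end{aligned}\tag{2.1}$$
Suppose $g_r$ is diagonal in a frame independent of $r$, whose vectors have lengths $w_i$. Then the first line equals $-\sum_iw_i''/w_i$. The last term of the third line is diagonal, with entries
$$-\frac{w_i''}{w_i}-\frac{w_i'}{w_i}\sum_{j\ne i}\frac{w_j'}{w_j}.\tag{2.2}$$

Next let $g_A=g_B+\zeta^2(dz+A)^2$ on $B\times S^1$, where $\zeta>0$ is a function and $A$ is a one-form on $B$. Put $F=dA$. For the unit vertical vector $U$ and horizontal lifts $X,Y$,
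$$\begin{aligned}\operatorname{Ric}(U,U)&=-\zeta^{-1}\Delta\zeta+\tfrac14\zeta^2\textstyle\sum_{i,j}F_{ij}^2,\\ \operatorname{Ric}(X,Y)&=\operatorname{Ric}_B(X,Y)-\zeta^{-1}\nabla^2\zeta(X,Y)-\tfrac12\zeta^2\langle\iota_XF,\iota_YF\rangle,\\ 2|\operatorname{Ric}(U,X)|&=|\zeta(\operatorname{div}F)(X)+3F(\nabla\zeta,X)|.\end{aligned}$$
In corresponding orthonormal frames we therefore have
$$|\operatorname{Ric}_{g_A}-\operatorname{Ric}_{g_0}|\le C(n)\big(\zeta^2|F|^2+\zeta|\operatorname{div}F|+|\nabla\zeta||F|\big).\tag{2.3}$$

Finally, we use the following form of Brouwer's theorem.

**Theorem 2.4 (Poincaré–Miranda [18]).** *Let $\Phi:\prod_{j=1}^J[a_j,b_j]\to\mathbb R^J$ be continuous. Suppose that, for every $j$, $\Phi_j\le0$ on the face $t_j=a_j$ and $\Phi_j\ge0$ on the face $t_j=b_j$. Then $\Phi$ has a zero.*

## 3. Prescribing eigenvalues by shearing along a space-filling curve

Throughout this section $n\ge20$ and $M=S^3\times S^3\times S^{n-6}$. Our main results are the following.

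**Theorem 3.1 (Prescribed eigenvalues).** *For every $Q\ge1$ there is a constant $C(n,Q)$ with the following property. For all $N\ge1$ and all $\mu_1,\dots,\mu_N\in[1,Q]$, there is a smooth metric $g$ on $M$ with $\operatorname{Ric}_g>0$ such that*

1. *every number occurs in the spectrum of $g$ at least twice as often as in the list $\mu_1,\dots,\mu_N$;*
2. *$\mathcal N_g(Q)\le C(n,Q)N$.*

**Theorem 3.2 (Linear multiplicity at every index).** *There is $c(n)>0$ such that, for every $k\ge1$, some smooth metric $g$ on $M$ with $\operatorname{Ric}_g>0$ has $m_k(g)\ge c(n)k$.*

Theorem 3.2 matches Proposition 2.2 up to the constant. Multiplicities are scale invariant, so its metrics may be normalized to satisfy $\operatorname{Ric}\ge n-1$.

We define the metrics on most of $M$ in subsection 3.1, estimate their curvature in subsection 3.2, and extend them to all of $M$ in subsection 3.3. Both theorems are proved at the end of subsection 3.4. Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $n$.

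### 3.1. A family of torus-invariant metrics

Put $p=n-8\ge12$. We view $S^{p+2}$ as $[0,r_*]\times S^p\times S^1$, with $S^p$ collapsed at $r=0$ and the circle, with angle $z$, collapsed at $r=r_*$. We view the $i$th copy of $S^3$ as $[0,6]\times S^1\times S^1$, with coordinates $(u_i,y_{2i-1},y_{2i})$. Its first circle collapses at $u_i=0$ and its second at $u_i=6$. The torus $T^5$ acts by rotating $y_1,\dots,y_4,z$.

Fix three smooth functions with values in $[0,1]$:

- a concave function $f$ on $[0,6]$, with $f(u)=\sin u$ near $0$ and $f=1$ on $[2,6]$;
- a function $\chi$ supported in $(2,4)$, with $\chi=1$ on the *middle interval* $[\frac52,\frac72]$;
- a function $\eta$ on $[0,\infty)$, with $\eta=1$ on $[0,\frac12]$ and $\eta=0$ on $[1,\infty)$.

We use the exponents
$$\alpha=0.51,\qquad\beta=0.01,\qquad\nu=0.765.$$
They satisfy
$$\alpha-\beta=\tfrac12,\qquad\nu-\beta=\tfrac{1+\alpha}2,\qquad2\alpha(\alpha+1)+4\beta(\beta+1)+\nu(\nu+1)<2.94.\tag{3.1}$$

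The parameters are $\delta,\varepsilon\in(0,1]$, $r_1\ge1$, $K\ge2$, and $L=4^m$ with $m\ge1$. With $\rho=(1+r^2)^{1/2}$, set
$$h=r\Big(1+\frac{r^2}{\varepsilon^2}\Big)^{-1/4},\qquad\varphi=\delta\rho^{-\beta},\qquad\zeta=\rho^{-\nu},\qquad a=4KL\rho^{-\alpha},$$
and $\psi(r,u)=\varphi(r)+\chi(u)a(r)$. Until we close the manifold, the metric is
$$\begin{aligned}g=dr^2+h^2g_{S^p}&+\sum_{i=1}^2\Big(\psi(r,u_i)^2du_i^2+\varphi^2f(u_i)^2dy_{2i-1}^2+\varphi^2f(6-u_i)^2dy_{2i}^2\Big)\\&+\zeta^2\Big(dz+\sum_{b=1}^4\gamma_b\,dy_b\Big)^2.\end{aligned}\tag{3.2}$$
Each copy of $S^3$ is thus a thin flat cylinder with two caps, and the cylinder shortens as $r$ grows. It remains to define the shear $\gamma=\gamma(r,u_1,u_2)\in\mathbb R^4$. For this we use the coordinates $x_i=4L(u_i-3)$, in which the middle interval is $|x_i|\le2L$.

The discrete Hilbert curve [13] is a bijection
$$H:\{0,\dots,L-1\}\to\{0,\dots,2^m-1\}^2$$
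with $H(0)=0$ and with consecutive values adjacent. It maps each aligned block of $4^l$ indices onto a square of side $2^l$. Two indices at distance at most $4^l$ therefore go to equal or adjacent squares, which gives $|H(i)-H(j)|\le5|i-j|^{1/2}$.

We run through this curve forwards and backwards by setting $P(j)=H(\max\{L-1-|j|,0\})$ for $j\in\mathbb Z$. Let $G:\mathbb R\to\mathbb R^2$ equal $P(j)$ on $[j-\frac14,j+\frac14]$. Between these plateaus, let it move along the segment from $P(j)$ to $P(j+1)$ with a fixed smooth profile. Then $G$ is supported in $[-L,L]$, has uniformly bounded derivatives of each order, and satisfies
$$|G(x)-G(x')|\le C|x-x'|^{1/2}.\tag{3.3}$$
At least one coordinate of $G(x)$ is always an integer.

**Lemma 3.3 (Averaging the curve).** *There is a smooth family $G_\sigma$, $\sigma\ge0$, supported in $[-2L,2L]$, with $G_0=G$, with $G_\sigma=0$ for $\sigma\ge L$, and with*
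$$|\partial_\sigma^i\partial_x^jG_\sigma|\le C(1+\sigma)^{1/2-i-j}\qquad(1\le i+j\le2).$$

*Proof.* Let $\kappa$ be a smooth probability density supported in $[-1,1]$, and put
$$G_\sigma(x)=\eta(\sigma/L)\int G(x-\sigma v)\kappa(v)\,dv.$$
For $\sigma\le1$ we differentiate $G$. For $\sigma\ge1$ we differentiate the kernel $\sigma^{-1}\kappa(\cdot/\sigma)$ instead. A derivative of order $i+j\ge1$ of this kernel has mean zero, support in $[-\sigma,\sigma]$, and $L^1$ norm at most $C\sigma^{-i-j}$. So (3.3) gives the bound. Derivatives of $\eta$ occur only for $L/2\le\sigma\le L$, where we also use $|G|\le CL^{1/2}$. ∎

Let $\Xi\subset\mathbb Z^4$ consist of the pairs $\xi=(\xi',\xi'')$ of nonzero values of $H$, so that $\#\Xi=(L-1)^2$. Fix a smooth function $\theta:\mathbb R^4\to[0,1]$ that equals $1$ for $|w|_\infty\le\frac14$ and is supported in $|w|_\infty<\frac12$. For tuning parameters $t=(t_\xi)\in[0,\frac18]^\Xi$ put
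$$T(w)=\sum_{\xi\in\Xi}t_\xi\,\theta(w-\xi).$$
Finally, fix a smooth nondecreasing function $\Sigma$ with $\Sigma(v)=0$ for $v\le1$ and $\Sigma(v)=v^{1+\alpha}$ for $v\ge2$. With $\sigma=\Sigma(r/r_1)$ we define
$$\gamma=\big(G_\sigma(x_1),G_\sigma(x_2)\big)+\eta\Big(\frac r{2r_1}\Big)\,T\big(G(x_1),G(x_2)\big)\,(1,1,0,0).\tag{3.4}$$

The components $\gamma_{2i-1},\gamma_{2i}$ and the derivative $\partial_{x_i}\gamma$ vanish unless $u_i$ lies in the middle interval. Also $\gamma$ is independent of $r$ for $r\le r_1$. Hence (3.2) is a smooth $T^5$-invariant metric, including at $r=0$ and at $u_i=0,6$. The shear vanishes for $r\ge2r_1L$.

Put $\varrho=1+r/r_1$. Since $1+\sigma$ is comparable to $\varrho^{1+\alpha}$, Lemma 3.3 and the chain rule give, for $j=1,2$,
$$|\partial_r^j\gamma|\le Cr_1^{-j}\varrho^{(1+\alpha)/2-j},\qquad|\partial_x^j\gamma|\le C\varrho^{(1+\alpha)(1/2-j)}.\tag{3.5}$$
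These bounds are uniform in $L$ and $t$.

### 3.2. A lower bound for the Ricci curvature

**Proposition 3.4 (Positive Ricci curvature).** *Let $\delta\in(0,1]$. Suppose that $r_1$ is sufficiently large in terms of $n,\delta$, and that $K$ is sufficiently large in terms of $n,\delta,r_1$. Then (3.2) satisfies $\operatorname{Ric}\ge\frac1{100}\rho^{-2}g$ for all $L$, $t$ and $\varepsilon$.*

Before giving the proof, we explain where the dimension comes from. The eigenvalue count will require $2\alpha>1$. The Hölder exponent of the curve forces $\nu\ge(1+\alpha)/2$. At the limiting values $\alpha=\frac12$, $\nu=\frac34$, $\beta=0$, the shrinking directions contribute $-\frac{45}{16}r^{-2}$ to the radial Ricci curvature. The sphere contributes $\frac p4r^{-2}$, and $p=12$ is the first value that compensates.

We first treat the metric without shear.

**Lemma 3.5.** *If $\gamma$ is replaced by $0$, then (3.2) satisfies $\operatorname{Ric}\ge\frac1{50}\rho^{-2}g$. The same holds if $a$ is also replaced by $0$. Both bounds hold even if the term $\operatorname{Ric}_{g_r}$ in (2.1) is omitted on the two copies of $S^3$.*

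*Proof.* With $v=r/\varepsilon$, differentiation gives
$$0<h'\le1,\qquad\frac1{2r}\le\frac{h'}h\le\frac1r,\qquad-\frac{h''}h=\frac{6+v^2}{4\varepsilon^2(1+v^2)^2}\ge\frac1{4\rho^2}.$$
For $w=\rho^{-s}$ with $s>0$ we have
$$\frac{w'}w=-\frac{sr}{\rho^2},\qquad\frac{w''}w=\frac{s((s+1)r^2-1)}{\rho^4}\le\frac{s(s+1)}{\rho^2}.$$
The quotients $\psi'/\psi$ and $\psi''/\psi$ are the same convex combination of the corresponding quotients for $\varphi$ and $a$. By (3.1),
$$\operatorname{Ric}(\partial_r,\partial_r)\ge(p/4-2.94)\rho^{-2}\ge0.06\,\rho^{-2}.$$

The only mixed terms that could be nonzero are those with the unit vectors $e_i$ in the directions $u_i$. By (2.1),
$$\operatorname{Ric}(\partial_r,e_i)=\Big(\frac{\psi'}\psi-\frac{\varphi'}\varphi\Big)\,e_i\big(\log(f(u_i)f(6-u_i))\big).$$
The first factor vanishes outside $(2,4)$, and the second vanishes on $[2,4]$.

In arclength, each copy of $S^3$ is a doubly warped product of two concave functions whose derivatives are never both nonzero. Its intrinsic curvature is therefore nonnegative.

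Now consider one of the seven shrinking directions $u_i,y_b,z$. The sum over the other directions in (2.2) is at least
$$\frac{p/2-(2\alpha+4\beta+\nu)}r\ge\frac4r.$$
For $w=\rho^{-s}$ with $s\in\{\alpha,\beta,\nu\}$, the entry (2.2) is thus at least $s(4-s-1)\rho^{-2}\ge\frac1{50}\rho^{-2}$. For $\psi$ the same bound follows by taking the convex combination.

Finally, all seven directions have $w'\le0$. The Ricci curvature along $S^p$ is therefore at least
$$(p-1)\frac{1-h'^2}{h^2}-\frac{h''}h\ge\frac1{4\rho^2}.$$
The bounds extend to the collapsed orbits by continuity. ∎

*Proof of Proposition 3.4.* We apply (2.3) with $F=\sum_bd\gamma_b\wedge dy_b$. Wherever $\gamma_b$ is nonzero, the vector $\partial_{y_b}$ has length $\varphi$ in the base metric. On the middle interval, $\partial_{x_i}$ has length $\psi/(4L)\ge K\rho^{-\alpha}$, and the coefficients of the base metric do not depend on $x_i$. Radial derivatives of $\gamma$ occur only for $r\ge r_1$, where the logarithmic radial derivatives of all warping functions are $O(1/\rho)$. Consequently
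$$\begin{aligned}|F|&\le C\varphi^{-1}\big(|\partial_r\gamma|+K^{-1}\rho^\alpha|\partial_x\gamma|\big),\\|\operatorname{div}F|&\le C\varphi^{-1}\big(|\partial_r^2\gamma|+\rho^{-1}|\partial_r\gamma|+K^{-2}\rho^{2\alpha}|\partial_x^2\gamma|\big).\end{aligned}$$

By (3.1), $\zeta/\varphi=\delta^{-1}\rho^{-(1+\alpha)/2}$. We have $\rho\le r_1\varrho$ everywhere, and $\rho\ge r_1\varrho/2$ for $r\ge r_1$. Inserting (3.5) yields
$$\rho\zeta|F|+\rho^2\zeta|\operatorname{div}F|\le\frac C\delta\Big(r_1^{-(1+\alpha)/2}+\frac{r_1^{(1+\alpha)/2}}K+\frac{r_1^{3(1+\alpha)/2}}{K^2}\Big).$$
The right-hand side is as small as we wish if first $r_1$ and then $K$ is large. Since $|\zeta'|\le\zeta/\rho$, the error in (2.3) is then at most $\frac1{100}\rho^{-2}$. Lemma 3.5 completes the proof. ∎

### 3.3. Closing the manifold

Fix $\delta,r_1,K$ as in Proposition 3.4.

**Proposition 3.6 (Extension to a closed manifold).** *There are constants $2r_1\le C_1<C_2$, independent of $L,t,\varepsilon$, with the following property. For every $r_2\ge C_2L^2$, the restriction of (3.2) to $r\le R:=C_1L^2$ extends to a smooth $T^5$-invariant metric on $M$ with $\operatorname{Ric}>0$ and $r_2<r_*\le r_2+2$. For $r\ge R$ the extension satisfies:*

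1. *it has no shear and does not depend on $t$;*
2. *$|\partial_z|\le\zeta(r_1)$, $|\partial_{y_b}|\le C$ and $|\partial_{u_i}|\le C+\chi(u_i)a(r)$;*
3. *the radius of $S^p$ is at most $2$ if $\varepsilon\le1/r_2$.*

*For $C_2L^2/2\le r\le r_2-1$ it equals*
$$dr^2+h^2g_{S^p}+\varphi^2(g^1+g^1)+\zeta^2dz^2,\tag{3.6}$$
*where $g^1$ is the round metric of radius $12/\pi$ on $S^3$. As $r_2$ varies in a compact interval, the extensions can be chosen to depend continuously on $r_2$ in the equivariant bi-Lipschitz sense.*

*Proof.* Since $R\ge2r_1L$, the shear already vanishes for $r\ge R$. We proceed in three steps.

*Step 1: removing the cylinders.* For $r\ge R$, (3.1) gives
$$a/\varphi\le D:=4K/(\delta\sqrt{C_1}).$$
Replace $a$ by $\eta(r/2R)\,a$. On $[R,2R]$ we then have
$$\psi'/\psi=\varphi'/\varphi+O(D/r),\qquad\psi''/\psi=\varphi''/\varphi+O(D/r^2).$$
As in Lemma 3.5, the mixed terms vanish and the copies of $S^3$ have nonnegative intrinsic curvature. The remaining terms differ by $O(D/r^2)$ from those for $a=0$. So $\operatorname{Ric}>0$ if $C_1$ is large.

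*Step 2: rounding the three-spheres.* Let
$$f_1(u)=\tfrac{12}\pi\sin\tfrac{\pi u}{12},\qquad f_\tau=(1-\tau)f+\tau f_1\quad(0\le\tau\le1).$$
Then
$$g^\tau=du^2+f_\tau(u)^2dy^2+f_\tau(6-u)^2d\tilde y^2$$
is a smooth family of smooth metrics on $S^3$, ending at the round metric $g^1$. The function $f_\tau$ is nondecreasing. Since $f\le u\le\frac\pi2f_1$, we also have
$$-f_\tau''/f_\tau\ge\tau(\pi/12)^2f_1/f_\tau\ge c\tau.$$
It follows that $\operatorname{Ric}_{g^\tau}\ge c\tau g^\tau$.

For $r\ge2R$ we use the metric $\varphi^2g^{\tau(r)}$ on both copies of $S^3$, where
$$\tau(r)=\Big(1-\eta\big(\Theta^{-1}\log(r/2R)\big)\Big)^2,\qquad\Theta\ge1.$$
Then $|\tau'|\le C\sqrt\tau/(\Theta r)$ and $|\tau''|\le C/(\Theta r^2)$.

If $\tau$ is frozen, Lemma 3.5 gives $\operatorname{Ric}\ge\frac1{50}\rho^{-2}$, with an additional $c\tau\varphi^{-2}$ along $S^3\times S^3$. By (2.1), the variation of $\tau$ changes the radial and tangential parts by $O(1/(\Theta r^2))$. It also adds mixed terms, between $\partial_r$ and $S^3\times S^3$, of size at most $C\sqrt\tau/(\Theta r\varphi)$. For $s\in\mathbb R$ and $X$ tangent to $S^3\times S^3$,
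$$\frac{C\sqrt\tau}{\Theta r\varphi}|s||X|\le\frac{c\tau}{\varphi^2}|X|^2+\frac{C's^2}{\Theta^2r^2}.$$
Hence $\operatorname{Ric}>0$ for a sufficiently large $\Theta=\Theta(n)$. From $r=2e^\Theta R$ onwards the metric is (3.6). We take $C_2\ge4e^\Theta C_1$.

*Step 3: collapsing the last circle.* Put $s=r_*-r$ and $\ell=r_*-r_2$. For $0\le s\le\ell$, replace $\zeta,h,\varphi$ in (3.6) by
$$\hat\zeta=\omega_1^{-1}\sin(\omega_1s),\qquad\hat h=h_*\cos(\omega_2s),\qquad\hat\varphi=\varphi_*\cosh(\omega_3s).$$
These functions close the metric smoothly at $s=0$. Their values and first derivatives match at $r_2$ if
$$\omega_1=\frac{\sqrt{1-\zeta'^2}}\zeta,\qquad\omega_1\ell=\arccos|\zeta'|,\qquad\omega_2\tan(\omega_2\ell)=\frac{h'}h,\qquad\omega_3\tanh(\omega_3\ell)=\frac{|\varphi'|}\varphi,$$
and $h_*,\varphi_*$ are chosen accordingly. Here the right-hand sides are evaluated at $r_2$, and $\omega_2\ell<\pi/2$. For large $r_2$ these equations give
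$$\zeta(r_2)\le\ell\le2\zeta(r_2),\qquad\omega_1\ge1,\qquad\omega_2\ell<0.9,\qquad\omega_3^2\le\frac2{r_2\ell}\le Cr_2^{\nu-1}.$$

The logarithmic derivatives with respect to $s$ satisfy
$$0\le\partial_s\log\hat\zeta\le1/s,\qquad\partial_s\log\hat h\le0,\qquad0\le\partial_s\log\hat\varphi\le\min\{\omega_3,\omega_3^2s\}.$$
Moreover, $|\partial_s\hat h|\le1$ and $\hat\varphi\le1$. By (2.1) and (2.2), the Ricci curvature is at least

- $\omega_1^2-6\omega_3^2$ in the directions $r$ and $z$;
- $2(\pi/12)^2-7\omega_3^2$ along $S^3\times S^3$;
- $\omega_2^2>0$ along $S^p$.

Since $\nu<1$, all three bounds are positive when $C_2$ is large.

The three warping functions are $C^1$ and piecewise smooth at $r_2$, and the Ricci curvatures are affine in their second derivatives. We mollify all three with one narrow kernel, and patch to the original functions with a cutoff in a small neighbourhood of $r_2$. Near $r_2$ the new vector of second derivatives is a convex combination of nearby old ones, and the first jets converge uniformly as the kernel narrows. Where the cutoff varies, the convergence is smooth. Thus $\operatorname{Ric}>0$ is preserved. The same kernel and cutoff, translated, work for all $r_2$ in a compact interval, which gives the asserted continuity.

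Properties 1 and 2 are immediate from the construction. Property 3 follows from $h\le\sqrt{\varepsilon r}$ and $\cos0.9>\frac12$. ∎

### 3.4. Eigenvalue estimates and proofs of the main results

Let $g(t,r_2)$ denote the metric of Proposition 3.6. For $\xi\in\Xi$, let $\mathcal H_\xi\subset L^2(M;\mathbb C)$ consist of the functions that transform under $T^5$ by the character $e^{i(z+\xi\cdot y)}$. This closed subspace reduces the Laplacian. Its lowest eigenvalue $E_\xi(t,r_2)$ is the minimum of the Rayleigh quotient on $\mathcal H_\xi\cap H^1$. It is therefore continuous in $(t,r_2)$, and so is each $\lambda_k$.

**Proposition 3.7 (Separate control of the characters).** *There is $\Lambda=\Lambda(n)>0$ such that, whatever the values of the other parameters,*
$$E_\xi\le\Lambda\quad\text{if }t_\xi=0,\qquad\qquad E_\xi\ge\min\Big\{\frac1{64\delta^2},\,r_1\Big\}\quad\text{if }t_\xi=\tfrac18.$$

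**Proposition 3.8 (Total number of eigenvalues).** *If $r_2=C_2L^2$ and $\varepsilon\le1/r_2$, then for every $\lambda>0$ we have $\mathcal N_{g(t,r_2)}(\lambda)\le C_3L^2$. Here $C_3$ depends on $n,\delta,r_1,K,\lambda$, but not on $L,t,\varepsilon$.*

*Proof of Proposition 3.7.* Suppose first that $t_\xi=0$. Choose integers $j_1,j_2$ with $(P(j_1),P(j_2))=\xi$. On the box
$$\tfrac12\le r\le1,\qquad|x_1-j_1|\le\tfrac14,\qquad|x_2-j_2|\le\tfrac14,$$
formula (3.4) gives $\gamma=\xi$. Take $v=V(r,x_1,x_2)e^{i(z+\xi\cdot y)}$, where $V$ is a translate of a fixed bump function supported in the box. Then
$$|\nabla v|^2=|\partial_rV|^2+\Big(\frac{4L}\psi\Big)^2|\partial_xV|^2+\zeta^{-2}V^2.$$
On the box, $4L/\psi\le1$ and $\zeta^{-2}\le2$. The volume density is proportional to $h^p\zeta\varphi^4\psi^2$, and it varies there by a factor depending only on $n$. Hence $E_\xi\le\Lambda(n)$.

Now suppose that $t_\xi=\frac18$. We claim that $|\gamma-\xi|\ge\frac18$ wherever $r\le r_1$. In this region
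$$\gamma=w+T(w)(1,1,0,0),\qquad w=(G(x_1),G(x_2)).$$
If $|w-\xi|_\infty>\frac14$, the claim follows from $0\le T\le\frac18$. Otherwise $T(w)=\frac18$. One of $w_1,w_2$ is an integer, so it equals the corresponding coordinate of $\xi$. That coordinate of $\gamma-\xi$ is then exactly $\frac18$, which proves the claim.

Let $v\in\mathcal H_\xi\cap H^1$. The vector fields $\partial_{y_b}-\gamma_b\partial_z$ and $\partial_z$ are mutually orthogonal. They act on $v$ as multiplication by $i(\xi_b-\gamma_b)$ and by $i$. For $r\le r_1$ the first four have length at most $\delta$, so almost everywhere
$$|\nabla v|^2\ge\delta^{-2}|\xi-\gamma|^2|v|^2\ge\frac{|v|^2}{64\delta^2}.$$
For $r\ge r_1$ we use only $\partial_z$ and obtain $|\nabla v|^2\ge\zeta(r_1)^{-2}|v|^2\ge r_1|v|^2$. Integration completes the proof. ∎

*Proof of Proposition 3.8.* Every point of $M$ is within distance $3$ of a slice $r=j$ with $j\in\mathbb Z\cap[0,r_2]$. On such a slice, each $u_i$-interval has length at most $C+CKL(1+j)^{-\alpha}$.

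The fibres $S^p\times T^5$ over the $(u_1,u_2)$-square have diameter at most $C$, regardless of the shear. Indeed, the $y$-coordinates can be adjusted along the horizontal fields $\partial_{y_b}-\gamma_b\partial_z$, which have bounded length, and then $z$ can be adjusted along its circle. Thus $M$ is covered by at most
$$C\sum_{0\le j\le r_2}\big(1+KL(1+j)^{-\alpha}\big)^2\le C(r_2+K^2L^2)$$
balls of radius $C$. The last inequality uses $2\alpha>1$. The claim follows from Lemma 2.1. ∎

*Proof of Theorem 3.1.* Choose $\delta\le1$ with $1/(64\delta^2)\ge Q\Lambda$. Then choose $r_1\ge Q\Lambda$ and $K$ as in Proposition 3.4. These numbers depend only on $n$ and $Q$.

Let $L=4^m\ge4$ be minimal with $(L-1)^2\ge N$, so that $L^2\le CN$. Put $r_2=C_2L^2$ and $\varepsilon=1/r_2$. Select distinct $\xi_1,\dots,\xi_N\in\Xi$, and set all other tuning parameters to zero.

By Proposition 3.7, the map
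$$(t_{\xi_1},\dots,t_{\xi_N})\longmapsto(E_{\xi_j}-\Lambda\mu_j)_{j=1}^N$$
satisfies the hypotheses of Theorem 2.4 on $[0,\frac18]^N$. At a zero of this map, $\Lambda\mu_j$ has an eigenfunction in $\mathcal H_{\xi_j}$ for each $j$. These eigenfunctions and their complex conjugates belong to the $2N$ distinct characters $\pm(\xi_j,1)$, so they are linearly independent.

By Proposition 3.8, at most $C(n,Q)N$ eigenvalues lie in $[0,Q\Lambda]$. Multiplying the metric by $\Lambda$ divides all eigenvalues by $\Lambda$ and gives both assertions. ∎

*Proof of Theorem 3.2.* Choose $\delta,r_1,K$ as above with $Q=1$. Let $C_3=C_3(n)$ be the constant of Proposition 3.8 for $\lambda=\Lambda$. If $k<16C_3$, any metric of positive Ricci curvature satisfies $m_k\ge1\ge k/(16C_3)$. Otherwise let $L=4^m\ge4$ be maximal with $C_3L^2\le k$, so that $k<16C_3L^2$.

We use $r_2$ as one more parameter, ranging over an interval $[r_2^-,r_2^+]$ with $r_2^-=C_2L^2$. Consider the region where the metric is (3.6). On an interval $2^j\le r\le2^{j+1}$ in this region, the volume density varies by a factor depending only on $n$. Such an interval therefore supports a radial function with Rayleigh quotient at most $C4^{-j}$, uniformly in $\varepsilon$. Choose $r_2^+$ so large that the region contains $k+1$ of these intervals with $C4^{-j}<\Lambda$. Then put $\varepsilon=1/r_2^+$.

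For every $t$, the min-max principle gives $\lambda_k<\Lambda$ at $r_2=r_2^+$. Proposition 3.8 gives $\lambda_k>\Lambda$ at $r_2=r_2^-$. Together with Proposition 3.7, this shows that
$$(t,r_2)\longmapsto\big((E_\xi-\Lambda)_{\xi\in\Xi},\ \Lambda-\lambda_k\big)$$
satisfies the hypotheses of Theorem 2.4. At a zero we have $\lambda_k=\Lambda=E_\xi$ for all $\xi\in\Xi$. Hence
$$m_k\ge2(L-1)^2\ge L^2\ge\frac k{16C_3}.\qquad∎$$

## 4. Conclusions

Under nonnegative Ricci curvature the number of eigenvalues is determined, up to constants, by covering numbers. We have shown that this rigidity does not extend to the positions of the eigenvalues within a dyadic window. On $S^3\times S^3\times S^{n-6}$ with $n\ge20$, a fixed proportion of them can be prescribed exactly while the Ricci curvature stays positive. In particular, for all $k\ge1$,
$$c(n)k\le\sup_{\operatorname{Ric}\ge0}m_k\le C(n)k,$$
where the supremum is over closed connected $n$-manifolds.

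Theorem 3.1 also applies to lists whose empirical measures converge to a given probability measure on $[1,Q]$. Along a subsequence, the normalized counting measures on $[0,Q]$ then converge to a measure that dominates a positive multiple of the given one. Such limits can therefore have atoms or singular continuous parts.

The construction does not control the remaining eigenvalues, and it gives only a small proportion of prescribed ones. It also relies on collapse. We do not claim that $20$ is the smallest possible dimension, and we leave the order of the largest multiplicity in dimensions $3\le n\le19$ open.

## References

1. L. Bérard-Bergery, *Quelques exemples de variétés riemanniennes complètes non compactes à courbure de Ricci positive*, C. R. Acad. Sci. Paris 302 (1986).
2. A. L. Besse, *Einstein Manifolds*, Springer, 1987.
3. Z. Chen, C.-G. Long and S. Zhang, *Arbitrary Dirichlet eigenvalue multiplicities on smooth star-shaped Euclidean domains*, arXiv:2610.39794.
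4. S.-Y. Cheng, *Eigenvalue comparison theorems and its geometric applications*, Math. Z. 143 (1975).
5. S.-Y. Cheng, *Eigenfunctions and nodal sets*, Comment. Math. Helv. 51 (1976).
6. D. Cianci, C. Judge, S. Lin and C. Sutton, *Spectral multiplicity and nodal sets for generic torus-invariant metrics*, arXiv:2207.14405.
7. T. H. Colding and A. Naber, *Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications*, Geom. Funct. Anal. 23 (2013).
8. Y. Colin de Verdière, *Construction de laplaciens dont une partie finie du spectre est donnée*, Ann. Sci. École Norm. Sup. 20 (1987).
9. X. Dai, S. Honda, J. Pan and G. Wei, *Singular Weyl's law with Ricci curvature bounded below*, arXiv:2208.13962.
10. C. S. Gordon and E. N. Wilson, *The spectrum of the Laplacian on Riemannian Heisenberg manifolds*, Michigan Math. J. 33 (1986).
11. M. Gromov, *Metric Structures for Riemannian and Non-Riemannian Spaces*, Birkhäuser, 1999, Appendix C.
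12. A. Hassannezhad, G. Kokarev and I. Polterovich, *Eigenvalue inequalities on Riemannian manifolds with a lower Ricci curvature bound*, J. Spectr. Theory 6 (2016); arXiv:1510.07281.
13. D. Hilbert, *Über die stetige Abbildung einer Linie auf ein Flächenstück*, Math. Ann. 38 (1891).
14. L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. 121 (1968).
15. J. R. Lee and Y. Makarychev, *Eigenvalue multiplicity and volume growth*, arXiv:0806.1745.
16. P. Li and S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
17. J. Lohkamp, *Discontinuity of geometric expansions*, Comment. Math. Helv. 71 (1996).
18. C. Miranda, *Un'osservazione su un teorema di Brouwer*, Boll. Un. Mat. Ital. (2) 3 (1940).
19. P. Nabonnand, *Sur les variétés riemanniennes complètes à courbure de Ricci positive*, C. R. Acad. Sci. Paris 291 (1980).
20. J. Pan and G. Wei, *Examples of Ricci limit spaces with non-integer Hausdorff dimension*, Geom. Funct. Anal. 32 (2022).
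21. G. Perelman, *Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers*, in Comparison Geometry, MSRI Publ. 30, 1997.
22. G. Wei, *Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups*, Bull. Amer. Math. Soc. 19 (1988).
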